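\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\title[Finite extensions of CAT(0) groups]{Finite extensions of CAT(0) groups which are not CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a torsionfree group with six generators and six relators which acts geometrically on no CAT(0) space, although a subgroup of index two is the fundamental group of a finite nonpositively curved $2$-complex. So being a CAT(0) group is not a commensurability invariant. Every nontrivial finite group occurs as the quotient in such an extension. In each dimension $d\ge 4$ we obtain a closed manifold which has no locally CAT(0) metric, while a double cover has one. The same obstruction shows that the mapping class groups of the closed surface of genus two and of the sphere with at least five marked points are not CAT(0).
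\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{Three virtually abelian groups joined in a cycle}\label{subsec:setup}

We fix the following terminology and data:

\begin{itemize}
\item An action is \emph{geometric} if it is isometric, proper and cocompact. A \emph{CAT(0) group} is a group with a geometric action on a proper CAT(0) space. \emph{Nonpositively curved} means locally CAT(0);

\item Let $1\to L\to\Delta\to G\to 1$ be an extension of a finite group $G$ by a lattice $L\cong\Z^n$. The group $G$ acts on $L$ by conjugation;

\item Let $u,v\in L$ be linearly independent;

\item For $i\in\Z/3$ let $(\Delta_i,L_i,u_i,v_i)$ be a copy of $(\Delta,L,u,v)$. Put
\[
\Gamma:=(\Delta_1*\Delta_2*\Delta_3)\big/\langle\!\langle\,[v_1,u_2],\,[v_2,u_3],\,[v_3,u_1]\,\rangle\!\rangle;
\]

\item Let $\Gamma_0$ be the kernel of the epimorphism $\Gamma\to G$ given by the three projections $\Delta_i\to G$.
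\end{itemize}

In the \emph{Klein bottle example} we take $\Delta=\langle s,y\mid sys^{-1}y\rangle$, $L=\langle s^2,y\rangle$, $u=s^2y$ and $v=s^2y^2$. Then $G=\Z/2$ and
\begin{equation}\label{eq:example}
\Gamma=\bigl\langle\, s_i,y_i\ (i\in\Z/3)\bigm| s_iy_is_i^{-1}y_i,\ \ [s_i^2y_i^2,\,s_{i+1}^2y_{i+1}]\,\bigr\rangle .
\end{equation}

\subsection{Finite extensions of CAT(0) groups}

A subgroup of finite index in a CAT(0) group is a CAT(0) group. It is a long-standing question whether the converse holds. The next two theorems, proved in Section~\ref{sec:Gamma}, show that it does not. We know of no earlier counterexample.

\begin{theorem}[A virtually CAT(0) group which is not CAT(0)]\label{the:main}
Let $\Gamma$ be the group~\eqref{eq:example}. Then:
\begin{enumerate}
\item $\Gamma$ is not a CAT(0) group;
\item Its subgroup $\Gamma_0$ of index two is the fundamental group of a finite nonpositively curved piecewise Euclidean $2$-complex;
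\item $\Gamma$ has a finite $2$-dimensional classifying space, and so is torsionfree;
\item $\Gamma$ is a retract of a CAT(0) group.
\end{enumerate}
\end{theorem}

In particular, the class of CAT(0) groups is not closed under retracts either.

\begin{theorem}[Arbitrary finite quotients]\label{the:general}\
\begin{enumerate}
\item Let $p$ be an odd prime, $n\ge1$, and $\Delta=\Z^n\rtimes_\rho\Z/p$, where $\rho$ fixes no nonzero vector. For suitable $u,v\in\Z^n$, the group $\Gamma_0$ is CAT(0) and $\Gamma=\Gamma_0\rtimes\Z/p$ is not;
\item For every finite group $G\neq 1$ there is an extension $1\to\Gamma_0\to\Gamma\to G\to1$ in which $\Gamma_0$ is a torsionfree CAT(0) group and $\Gamma$ is not CAT(0). There is such an extension which splits, and there is one with $\Gamma$ torsionfree.
\end{enumerate}
\end{theorem}

\subsection{Closed manifolds}

Section~\ref{sec:manifolds} transports the example to manifolds.

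\begin{theorem}[Nonpositive curvature does not descend along double covers]\label{the:manifolds}
For every $d\ge4$ there is a closed aspherical PL manifold $N$ of dimension $d$ such that a double cover of $N$ has a nonpositively curved piecewise Euclidean metric and $\pi_1(N)$ is not a CAT(0) group.
\end{theorem}

\subsection{Mapping class groups}

Let $\Mod_{g,m}$ be the orientation preserving mapping class group of the closed surface of genus $g$ with $m$ marked points, which may be permuted. For $g\ge3$ it has no proper semisimple action on a complete CAT(0) space~\cite{KL}, whereas $\Mod_{2,0}$ has one~\cite{Bri10}. In Section~\ref{sec:mcg} we prove

\begin{theorem}[Mapping class groups in low genus]\label{the:mcg}
The groups $\Mod_{0,m}$ for $m\ge5$ and the group $\Mod_{2,0}$ are not CAT(0).
\end{theorem}

By a theorem of T.~Brady~\cite{Brady}, a subgroup of index five in $\Mod_{0,5}$ is CAT(0). So this classical group is a counterexample as well.

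\subsection{The method and earlier work}

Our method has an analogue in the paper~\cite{DL} of Davis and L\"uck on flat torus bundles with fundamental group $\Z^n\rtimes_\rho\Z/p$. They study a manifold structure on such a bundle by lifting it to the cover belonging to the lattice and measuring it along subtori. The resulting invariant has to be fixed by the holonomy. We use their groups as building blocks in Theorem~\ref{the:general}~(1). For us the invariant attached to a torus is an inner product, and being fixed by the holonomy forces certain angles to be small. Surgery theory and the Farrell--Jones Conjecture are not needed here.

A finite extension of a CAT(0) group always acts properly and semisimply on a finite power of the given space. Hence arguments which use only translation lengths, such as Gersten's~\cite{Ger}, cannot suffice. Cocompactness enters through Theorem~\ref{the:angle_sum}, which bounds the angle sum of a cycle of flats from below by $2\pi$. This inequality is not preserved when inner products are averaged over a finite group.

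The closest earlier result we know is due to Bridson~\cite{Bri01}: the least dimension of a CAT(0) space with a proper semisimple action can drop on passing to a subgroup of finite index. Angle sums in links were used by N.~Brady and Crisp~\cite{BC} and by Crisp and Paoluzzi~\cite{CP} to restrict actions on $2$-dimensional spaces. We take angle sums at infinity and need no bound on the dimension. The relation between flats and the topology of asymptotic cones goes back to Kleiner~\cite{Kle}. Lemma~\ref{lem:winding} is essentially a special case of the half-flat criterion for Morse flats of Huang, Kleiner and Stadler~\cite{HKS}, and we include a direct proof. The construction in Section~\ref{sec:manifolds} is Hu's relative version~\cite{Hu} of Gromov's hyperbolization. An Artin group without a geometric CAT(0) action was recently constructed in~\cite{OAI}; we do not use that work.

Sections~\ref{sec:cat0} and~\ref{sec:Delta} contain standard facts and some linear algebra. The angle sum inequality is proved in Section~\ref{sec:angle_sum}. Section~\ref{sec:Gamma0} builds a nonpositively curved space for $\Gamma_0$, and Section~\ref{sec:Gamma} shows that $\Gamma$ violates the inequality. Sections~\ref{sec:manifolds} and~\ref{sec:mcg} treat manifolds and mapping class groups. Some remaining questions are listed in Section~\ref{sec:questions}.


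\section{Preliminaries about CAT(0) spaces}\label{sec:cat0}

\subsection{Flat tori}

Let a group $\Lambda$ act geometrically on a proper CAT(0) space $X$. Write $|g|$ for the translation length of $g\in\Lambda$. It depends only on the conjugacy class of $g$.

\begin{lemma}\label{lem:flat_tori}
Let $E\subseteq\Lambda$ be free abelian of rank $k$, with centralizer $C(E)$. Let $\Min(E)$ be the set of points which every $e\in E$ moves by exactly $|e|$.
\begin{enumerate}
\item The set $\Min(E)$ is nonempty, closed and convex, and it splits as $Y\times\R^k$. The group $E$ acts trivially on $Y$ and as a lattice of translations on $\R^k$. So $E\otimes\R=\R^k$ has an inner product whose norm on $E$ is the translation length;
\item The group $C(E)$ preserves the splitting and acts on $\R^k$ by translations. This defines a homomorphism $\tau_E\colon C(E)\to E\otimes\R$, and $|g|^2=|g|_Y^2+|\tau_E(g)|^2$, where $|g|_Y$ is the translation length on $Y$. On a finitely generated free abelian group $E'\supseteq E$, the map $\tau_E$ is the orthogonal projection;
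\item The group $C(E)/E$ acts geometrically on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is the Flat Torus Theorem~\cite[II.7.1]{BH}.
\\[1mm]
(2) The same theorem gives the invariance of the splitting. An isometry of $\R^k$ which commutes with a lattice of translations is a translation. Translation lengths can be computed on any invariant closed convex subset, which gives the formula. A flat on which $E'$ acts by translations lies in $\Min(E)$ and has the form $Y'\times\R^k$, which gives the last claim.
\\[1mm]
(3) Choose a compact set $D$ with $\Lambda D=X$. If $gD$ meets $\Min(E)$, then for each $e\in E$ the element $g^{-1}eg$ moves a point of $D$ by $|e|$. Apply this to a basis of $E$. By properness, all such $g$ lie in finitely many cosets $C(E)g_j$. Hence $C(E)$ acts cocompactly on $\Min(E)$, and so on $Y$. The action of $C(E)/E$ on $Y$ is proper because $E$ acts cocompactly on $\R^k$.
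\end{proof}

If $a$ and $b$ generate a copy of $\Z^2$, assertion~(1) defines their \emph{angle} $\angle(a,b)\in(0,\pi)$. It is determined by $|a|$, $|b|$ and $|ab|$, so it is invariant under simultaneous conjugation. For $a$ of infinite order and $g\in C(a)$, let $(a\mid g)$ be the inner product of $a$ with $\tau_{\langle a\rangle}(g)$. Then $(a\mid -)\colon C(a)\to\R$ is a homomorphism, $(a\mid a)=|a|^2$, and
\begin{equation}\label{eq:pairing}
(a\mid b)=|a|\,|b|\cos\angle(a,b)\qquad\text{if }\langle a,b\rangle\cong\Z^2 .
\end{equation}

\subsection{Asymptotic cones}\label{subsec:cones}

Fix a nonprincipal ultrafilter $\omega$ on the positive integers and a point $x_0\in X$. Let $X_\omega$ be the ultralimit of the pointed spaces $(X,d/j,x_0)$, and let $o$ be its base point. It is a CAT(0) space, and its geodesic segments are ultralimits of geodesic segments~\cite[II.3.10]{BH}. A flat plane $F\subseteq X$ yields a flat plane $F_\omega\subseteq X_\omega$ through $o$. A quasi-isometry induces a homeomorphism of asymptotic cones.

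The boundary $\partial X$ with the angular metric is CAT(1) by~\cite[II.9.13]{BH}. A loop of length less than $2\pi$ in it lies in a ball of radius less than $\pi$, and hence is nullhomotopic~\cite[II.1.4]{BH}. Sending a geodesic ray $c$ to the sequence $(c(j))_j$ defines a map $\iota$ from $\partial X$ to the unit sphere about $o$ in $X_\omega$. By~\cite[II.9.8]{BH} it satisfies $d(\iota\xi,\iota\eta)=2\sin(\angle(\xi,\eta)/2)$, so it is continuous.

\subsection{Gluing}\label{subsec:gluing}

A \emph{local isometry} is a map which is locally an isometric embedding. We use three standard facts.

\begin{itemize}
\item[(G1)] A finite piecewise Euclidean $2$-complex is nonpositively curved if every embedded circle in every vertex link has length at least $2\pi$, see~\cite[II.5.2 and II.5.6]{BH}. In that case a circle of length exactly $2\pi$ is isometrically embedded in the link. So a cellwise isometric immersion of a flat torus is a local isometry;
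\item[(G2)] Let $V$ and $W$ be compact and nonpositively curved, and let $f_\pm\colon W\to V$ be local isometries. Attaching the \emph{tube} $W\times[-1,1]$ to $V$ along $f_\pm$ gives a nonpositively curved space in which $V$ is locally convex, see~\cite[II.11.13]{BH};
\item[(G3)] The universal cover of a compact connected nonpositively curved space is CAT(0). A local isometry of such spaces lifts to an isometric embedding of universal covers, see~\cite[II.4.1 and II.4.14]{BH}.
\end{itemize}


\section{Preliminaries about the group $\Delta$}\label{sec:Delta}

In this section $L$ is written additively.

\begin{definition}\label{def:admissible}
The pair $(u,v)$ is \emph{admissible} if the following conditions hold:
\begin{itemize}
\item[(A)] Every $G$-invariant inner product on $L\otimes\R$ satisfies $\angle(u,v)<\pi/6$;
\item[(B)] There are inner products $Q_1,Q_2,Q_3$ on $L\otimes\R$ such that for each $g\in G$ we have $Q_i(gu,gv)=0$ for at least one $i$.
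\end{itemize}
\end{definition}

\beg{lemma}\label{lem:admissible}
\begin{enumerate}
\item The pair $(u,v)$ of the Klein bottle example is admissible;
\item Every group $\Z^n\rtimes_\rho\Z/p$ as in Theorem~\ref{the:general}~(1) has an admissible pair;
\item If $G\neq1$ and $L\otimes\Q$ contains the regular representation, then $\Delta$ has an admissible pair.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we choose $t\in G$ and $u\in L$ such that $u$ and $tu$ are independent, and $v$ is a positive multiple of $3u-tu$. For an invariant inner product, $3u-tu$ lies in the ball of radius $|u|$ about $3u$. Hence $\angle(u,v)\le\arcsin(1/3)<\pi/6$, which is~(A).

Call $I\subseteq G$ \emph{good} if it contains no coset $g\langle t\rangle$ and the vectors $hu$ for $h\in I\cup It$ are linearly independent. For good $I$ we can order $I\cup It$ so that $g<gt$ for all $g\in I$. Put $e_{gt}=3gu-gtu$ for $g\in I$, and $e_h=hu$ for $h\in I\setminus It$. This change of basis is triangular, so $gu$ lies in the span of the $e_h$ with $h\le g$. Choose an inner product in which the $e_h$ are orthonormal. Then $gu$ is orthogonal to $e_{gt}$, and hence to $gv$, for all $g\in I$. Thus~(B) holds if $G$ is covered by at most three good sets.
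\\[1mm]
(1) Put $x=s^2$ and let $t$ generate $G$. Then $u=x+y$, $tu=x-y$ and $3u-tu=2v$. The sets $\{1\}$ and $\{t\}$ are good.
\\[1mm]
(2) Let $t$ be a generator and $u\ne0$. The norm element of $\Z/p$ acts as zero, so $L\otimes\Q$ is a vector space over the $p$-th cyclotomic field. Hence any $p-1$ consecutive vectors $t^ju$ are independent, and any $p-2$ consecutive powers of $t$ form a good set. Finally, $3(p-2)\ge p$.
\\[1mm]
(3) Take any $t\ne1$, and choose $u$ such that the vectors $gu$, $g\in G$, are independent. A set of representatives for $G/\langle t\rangle$ is good, and so is its complement.
\end{proof}


\section{The angle sum of a cycle of flats}\label{sec:angle_sum}

\begin{definition}
A flat plane $F$ in a proper CAT(0) space $Z$ is \emph{solitary} if no other flat plane lies in a bounded neighborhood of $F$.
\end{definition}

Suppose that $F'\neq F$ lies in a bounded neighborhood of $F$. The convex function $d(-,F)$ is then constant on $F'$. By the Sandwich Lemma~\cite[II.2.12]{BH}, the two planes bound an isometrically embedded \emph{slab} $F\times[0,r]$ with $r>0$. Consequently $F$ is solitary if $Z$ is a $2$-complex, or if $F$ contains a nonempty open subset of $Z$.

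\begin{lemma}\label{lem:winding}
Let $F\subseteq Z$ be a solitary flat plane. Suppose that a group $E$ of isometries of $Z$ preserves $F$ and acts cocompactly on it. Let $q\in F_\omega$. If a loop in $F_\omega\setminus\{q\}$ is nullhomotopic in $Z_\omega\setminus\{q\}$, then its winding number about $q$ is zero.
\end{lemma}

\begin{proof}
Let $\pr\colon Z\to F$ be the nearest point projection and put $h(x)=d(x,\pr x)$. Both maps are $1$-Lipschitz, and we use the same letters for the induced maps on $Z_\omega$. Identify $F$ with $\R^2$, and identify $F_\omega$ with $\R^2$ by $(y_j)\mapsto\lim_\omega y_j/j$.

Assume that $f\colon D^2\to Z_\omega\setminus\{q\}$ restricts on $S^1$ to a loop in $F_\omega$ with nonzero winding number about $q$. We may take this loop to be polygonal. Choose $r>0$ such that the image of $f$ has distance at least $4r$ from $q$. Let $0<\varepsilon<1$.

\smallskip
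\emph{Step 1. There is a small triangle far from $F_\omega$ whose projection winds about some point.}
Triangulate $D^2$ so finely that the image of each triangle has diameter less than $\varepsilon r$ and each boundary edge is mapped to a segment. On each edge replace $f$ by the geodesic with the same endpoints. The projections of these finitely many geodesics are Lipschitz paths, so they cover a set of measure zero in $F_\omega$. Choose $q'\in F_\omega$ outside this set with $d(q,q')<r$.

The boundary loop has nonzero winding number about $q'$. This number is the sum of the winding numbers of the projected geodesic triangles. So there is a geodesic triangle $\Theta$, with sides shorter than $\varepsilon r$, such that $\pr(\Theta)$ has nonzero winding number about $q'$.

Let $x$ be a vertex of $\Theta$. Then $\pr(\Theta)$ lies in the open ball of radius $\varepsilon r$ about $\pr x$, and hence so does $q'$. Therefore $d(\pr x,q)<2r$. Since $d(x,q)\ge4r$, we get $h(x)>2r$.

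\smallskip
\emph{Step 2. The projection has almost isometric sections over large disks.}
Write $\Theta$ as an ultralimit of geodesic triangles $\Theta_j\subseteq Z$, with vertices $x_j$ corresponding to $x$. Let $U_j$ be the ball of radius $\varepsilon rj$ about $x_j$. The loops $\pr(\Theta_j)/j$ converge along $\omega$ to $\pr(\Theta)$. The convergence is uniform, because they have a common Lipschitz constant. Hence there is $\delta>0$ such that for $\omega$-almost all $j$:
\begin{itemize}
\item $\Theta_j\subseteq U_j$, and $h>rj>1$ on $U_j$;
\item $\pr(\Theta_j)$ has nonzero winding number about every point of the disk $D_j\subseteq F$ with center $jq'$ and radius $\delta j$.
\end{itemize}
Fix such a $j$. Since $U_j$ is contractible, $D_j\subseteq\pr(U_j)$. For $y\in D_j$ choose $\hat y\in U_j$ with $\pr\hat y=y$. Let $s(y)$ be the point of the segment $[y,\hat y]$ at distance $1$ from $y$. Then $\pr s(y)=y$ and $h(s(y))=1$. We claim
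\begin{equation}\label{eq:section}
d(y,z)\le d(s(y),s(z))\le d(y,z)+4\varepsilon\qquad\text{for }y,z\in D_j .
\end{equation}
The first inequality holds because $\pr$ is $1$-Lipschitz. For the second, suppose that $H:=h(\hat y)\le h(\hat z)$, and let $w\in[z,\hat z]$ have distance $H$ from $z$. Then $d(\hat z,w)=h(\hat z)-h(\hat y)\le d(\hat y,\hat z)$, and so $d(\hat y,w)\le4\varepsilon rj\le4\varepsilon H$. Convexity of the metric gives
\[
d(s(y),s(z))\le\Bigl(1-\frac1H\Bigr)d(y,z)+\frac1H\,d(\hat y,w)\le d(y,z)+4\varepsilon .
\]

\smallskip
\emph{Step 3. Passage to the limit.}
For each $k\ge2$, Step~2 with $\varepsilon=1/k$ gives a section $s_k$ over a disk of radius at least $k$. After applying elements of $E$, we may assume that the centers of these disks stay in a compact set. Then every $y\in F$ lies in all but finitely many of the disks. Since $Z$ is proper and $d(y,s_k(y))=1$, the limit $s_\infty(y)=\lim_\omega s_k(y)$ exists in $Z$. By~\eqref{eq:section}, the map $s_\infty\colon F\to Z$ is an isometric embedding. Its image has constant distance $1$ from $F$, so $F$ is not solitary. This is a contradiction.
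\end{proof}

In the next theorem the hypothesis concerns one action and the conclusion concerns every action.

\begin{theorem}[Angle sum inequality]\label{the:angle_sum}
Let $a_i$, $i\in\Z/k$, be elements of a group $\Lambda$, where $k\ge3$. Suppose:
\begin{enumerate}
\item Each $E_i=\langle a_i,a_{i+1}\rangle$ is isomorphic to $\Z^2$;
\item For $i\neq k$ the group $E_k\cap E_i$ has rank at most one;
\item $\Lambda$ acts geometrically on a proper CAT(0) space $Z$ which contains an $E_k$-invariant solitary flat plane.
\end{enumerate}
Then for every geometric action of $\Lambda$ on a proper CAT(0) space $X$, the angles measured in $X$ satisfy
\[
\sum_{i=1}^k\angle(a_i,a_{i+1})\ge2\pi .
\]
\end{theorem}

\begin{proof}
Choose a flat plane $F_i\subseteq X$ on which $E_i$ acts by translations. The plane $P_i=(F_i)_\omega$ is isometrically identified with $E_i\otimes\R$, with origin $o$. In both $P_{i-1}$ and $P_i$ the vector $a_i$ is the point $(a_i^jx_0)_j$.

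We first show that $P_k\cap P_i$ lies in a line for $i\neq k$. Let $w\in P_k\cap P_i$, and let $c(t)=y+tw$ for some $y\in F_k$. The function $d(c(t),F_i)$ is convex, and $\lim_\omega d(c(j),F_i)/j=0$. Hence it is bounded for $t\ge0$. So there are $g_j\in E_k$ and $h_j\in E_i$ such that $g_jx_0$ and $h_jx_0$ stay at bounded distance from $c(j)$. By properness, $h_j^{-1}g_j$ is constant on an infinite set of indices. For $j$ and $l$ in this set we have $g_jg_l^{-1}=h_jh_l^{-1}\in E_k\cap E_i$. Fix $l$, divide by $j$ in $E_k\otimes\R$, and let $j\to\infty$. We find $w\in(E_k\cap E_i)\otimes\R$, as desired.

Let $\Sigma_i\subseteq P_i$ be the circular sector of radius $1$ between the rays through $a_i$ and $a_{i+1}$. The arcs of these sectors form a loop $\gamma$. It is the image under $\iota$ of a loop in $\partial X$, made of arcs of the circles $\partial F_i$, whose length is the angle sum. Assume that this sum is less than $2\pi$. By Subsection~\ref{subsec:cones}, the loop $\gamma$ is then nullhomotopic within the unit sphere about $o$.

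Choose a point $q$ in the interior of $\Sigma_k$ which lies in no $P_i$ with $i\ne k$. The sectors $\Sigma_1,\dots,\Sigma_{k-1}$ provide a homotopy from $\partial\Sigma_k$ to $\gamma$ which avoids $q$. Since $d(o,q)<1$, the loop $\partial\Sigma_k$ is nullhomotopic in $X_\omega\setminus\{q\}$. Its winding number about $q$ in $P_k$ is $\pm1$.

Let $F\subseteq Z$ be the plane in hypothesis~(3). The group $E_k\cong\Z^2$ acts properly, hence cocompactly, on $F$. The orbit maps of $\Lambda$ define a quasi-isometry $X\to Z$ which takes $F_k$ to a set at finite Hausdorff distance from $F$. It induces a homeomorphism of pairs $(X_\omega,P_k)\to(Z_\omega,F_\omega)$. The image of $\partial\Sigma_k$ contradicts Lemma~\ref{lem:winding}.
\end{proof}


\section{A nonpositively curved space for $\Gamma_0$}\label{sec:Gamma0}

Let $A$ be the right-angled Artin group of the hexagon. It has generators $u_1,v_1,u_2,v_2,u_3,v_3$, and the relations say that cyclically consecutive generators commute. Its abelianization is $\Z^6$. Hence two consecutive generators span a copy of $\Z^2$, and two different subgroups of this kind meet in a group of rank at most one.

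A comparison of presentations shows that $\Gamma$ arises by amalgamating each $\Delta_i$ with $A$ along $\langle u_i,v_i\rangle\cong\Z^2$. In particular, $A$ and the $\Delta_i$ embed in $\Gamma$, and $A\subseteq\Gamma_0$.

\subsection{The hexagon complex}

Let $S$ be the presentation complex of $A$. It is a union of six tori with a single vertex. Make the cell of $[u_i,v_i]$ a Euclidean parallelogram of any shape, with angle $\theta_i$ between $u_i$ and $v_i$. These three cells have no edge in common, so their shapes can be chosen independently. Make the cell of $[v_i,u_{i+1}]$ a rectangle with the resulting side lengths.

\begin{lemma}\label{lem:hexagon}
If $\theta_j=\pi/2$ for some $j$, then every embedded circle in the vertex link of $S$ has length at least $2\pi$. Hence $S$ is nonpositively curved, and the inclusions of the six tori are local isometries.
\end{lemma}

\begin{proof}
The link has twelve vertices $u_i^\pm,v_i^\pm$. The $i$-th parallelogram contributes a circle $C_i$ of length $2\pi$, on which $u_i^\pm$ and $v_i^\pm$ are pairs of antipodes. The rectangles contribute edges of length $\pi/2$ from each of $v_i^\pm$ to each of $u_{i+1}^\pm$. We call these edges \emph{bridges}. Forgetting signs maps the link to the hexagon. The image of an embedded circle $\gamma$ is a cycle with coefficients in $\Z/2$.

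If this cycle is nonzero, then $\gamma$ has an edge over each side of the hexagon. So it contains three bridges and an edge of $C_j$, and these four edges have length $\pi/2$ each.

If the cycle is zero, then $\gamma$ has an even number of edges over each side. If it has no bridge, it is one of the $C_i$. If it has at least four bridges, we are done. Otherwise it consists of two bridges between $C_i$ and $C_{i+1}$ for some $i$, a path in $C_i$, and a path in $C_{i+1}$. The two bridges are distinct, so one of these paths joins antipodes and has length $\pi$. Again $\gamma$ has length at least $2\pi$.

The last sentence of the lemma follows from~(G1).
\end{proof}

\subsection{The general case}

\begin{theorem}[$\Gamma_0$ is CAT(0)]\label{the:Gamma0}
Let $(u,v)$ be admissible. Then $\Gamma_0$ is the fundamental group of a compact nonpositively curved space. Its universal cover contains a solitary flat plane which is invariant under $\langle v_3,u_1\rangle$.
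\end{theorem}

\begin{proof}
Join $S$ to each classifying space $B\Delta_i$ by a cylinder $T^2\times[-1,1]$ which represents $\langle u_i,v_i\rangle$ at both ends. The result has fundamental group $\Gamma$. Its cover belonging to $\Gamma_0$ consists of:
\begin{itemize}
\item A copy $S_g$ of $S$ for each $g\in G$;
\item A copy of $BL$ for each $i\in\Z/3$;
\item For each pair $(g,i)$, a cylinder joining the $i$-th parallelogram torus of $S_g$ to the $i$-th copy of $BL$. With suitable indexing it induces $u_i\mapsto gu$ and $v_i\mapsto gv$.
\end{itemize}
Up to homotopy equivalence we may replace each $BL$ by the torus $(L\otimes\R)/L$, and the maps from $T^2$ to it by linear maps.

Give the $i$-th torus the flat metric $Q_i$ of condition~(B). Give the $i$-th parallelogram of $S_g$ the shape of the parallelogram spanned by $gu$ and $gv$ with respect to $Q_i$. Give the cylinders the corresponding product metrics. By~(B), Lemma~\ref{lem:hexagon} applies to every $S_g$. So all attaching maps are local isometries, and the total space is nonpositively curved by~(G2).

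Consider the torus of $[v_3,u_1]$ in the copy of $S$ containing the base point. By~(G3) it lifts to a flat plane which is invariant under $\langle v_3,u_1\rangle$. Nothing is attached to the interior of its rectangle. So this plane contains an open subset of the universal cover and is solitary.
\end{proof}

\subsection{The Klein bottle example}\label{subsec:Klein}

Here the cylinders can be omitted. Take the one-point union of three affine Klein bottles $(L_i\otimes\R)/\Delta_i$. Represent $u_i$ and $v_i$ by straight loops at the base point, and attach three squares along the commutators $[v_i,u_{i+1}]$. This gives a finite $2$-dimensional polyhedron $B$ with $\pi_1(B)=\Gamma$. Let $J$ be its double cover belonging to $\Gamma_0$.

\begin{lemma}\label{lem:J}
The complex $J$ has a nonpositively curved piecewise Euclidean metric. For every triangulation of $B$ by affine simplices, the lifted simplices are locally convex in $J$.
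\end{lemma}

\begin{proof}
The complex $J$ consists of three tori, which have two points $o_g$, $g\in G$, in common, and six squares. The square with index $(g,i)$ is attached along two straight loops at $o_g$: the loop $gv$ in the $i$-th torus and the loop $gu$ in the next one. These loops are simple, because $gu,gv$ is a basis of $L$. Give the $i$-th torus the metric $Q_i$, and make the squares rectangles.

Consider the link of a point on one of the three tori. It is obtained from a \emph{core} by adding arcs of length $\pi$. At $o_g$ the core is a link as in Lemma~\ref{lem:hexagon}, and at any other point it is a circle of length $2\pi$. There is one arc for each side of a rectangle which passes through the point without ending there. Each arc joins two antipodes on a circle of length $2\pi$ in the core, and these have distance $\pi$ in the core.

An embedded circle which uses no arc lies in the core. If it uses one arc, it also contains a path of length at least $\pi$ in the core. If it uses two or more, these alone have length at least $2\pi$. So~(G1) applies. Finally, each lifted simplex is an affine simplex in one of the three tori or in one of the six tori formed by the rectangles. All of these map to $J$ by local isometries.
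\end{proof}


\section{Geometric actions of $\Gamma$}\label{sec:Gamma}

We allow a larger ambient group, as needed in Section~\ref{sec:manifolds}.

\begin{theorem}[Nonexistence of geometric actions]\label{the:nonexistence}
Let $(u,v)$ be admissible, and let $\Lambda$ be a group containing $\Gamma$. Let $\Lambda_0\subseteq\Lambda$ be a subgroup of finite index containing $A$. Suppose that $\Lambda_0$ acts geometrically on a proper CAT(0) space with a $\langle v_3,u_1\rangle$-invariant solitary flat plane. Then $\Lambda$ is not a CAT(0) group.
\end{theorem}

\begin{proof}
Suppose that $\Lambda$ acts geometrically on a proper CAT(0) space $X$. Then so does $\Lambda_0$. Translation lengths on $L_i$ are invariant under conjugation by $\Delta_i$. So the inner product which $X$ induces on $L_i\otimes\R$ is $G$-invariant, and~(A) gives $\angle(u_i,v_i)<\pi/6$.

For signs $e_1,e_2,e_3\in\{\pm1\}$ consider the cycle
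\[
u_1^{e_1},\ v_1^{e_1},\ u_2^{e_2},\ v_2^{e_2},\ u_3^{e_3},\ v_3^{e_3}
\]
in $\Lambda_0$. It satisfies the hypotheses of Theorem~\ref{the:angle_sum}. Three of its angles are the $\angle(u_i,v_i)$, and their sum is less than $\pi/2$.

Put $\beta_i=\angle(v_i,u_{i+1})$. The angle between $v_i^{e_i}$ and $u_{i+1}^{e_{i+1}}$ is $\beta_i$ if $e_i=e_{i+1}$, and $\pi-\beta_i$ otherwise. Its mean over the eight choices of signs is $\pi/2$. So for some choice these three angles add up to at most $3\pi/2$. The full angle sum is then less than $2\pi$, contrary to Theorem~\ref{the:angle_sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:general}]
Let $(u,v)$ be admissible. By Theorem~\ref{the:Gamma0}, the group $\Gamma_0$ acts freely and geometrically on a proper CAT(0) space, so it is a torsionfree CAT(0) group. By Theorem~\ref{the:nonexistence} with $\Lambda=\Gamma$ and $\Lambda_0=\Gamma_0$, the group $\Gamma$ is not CAT(0). If $\Delta\to G$ splits, so does $\Gamma\to G$. If $\Delta$ is torsionfree, so is the iterated amalgam $\Gamma$.
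\\[1mm]
(1) Apply Lemma~\ref{lem:admissible}~(2).
\\[1mm]
(2) Apply Lemma~\ref{lem:admissible}~(3). For a split extension take $\Delta=\Z G\rtimes G$. For a torsionfree one, write $G=\Phi/R$ with $\Phi$ free of finite rank $r\ge2$, and take $\Delta=\Phi/[R,R]$. This group is torsionfree~\cite{AK}. Its lattice $L=R/[R,R]$ is the first homology of the Cayley graph of $G$. The cellular chain complex of that graph shows $L\otimes\Q\cong\Q\oplus(\Q G)^{r-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
(1) This follows from Lemma~\ref{lem:admissible}~(1) and Theorems~\ref{the:Gamma0} and~\ref{the:nonexistence}.
\\[1mm]
(2) and (3) By Lemma~\ref{lem:J} the complex $J$ is nonpositively curved. Hence $J$ and $B$ are aspherical.
\\[1mm]
(4) Make all six cells of $S$ unit squares. Then $S\times\R/\Z$ is nonpositively curved. Define $\phi\colon A\to\Z$ by $\phi(u_i)=4$ and $\phi(v_i)=5$. Embed the torus of $[u_i,v_i]$ in $S\times\R/\Z$ as the graph of the linear map given by $\phi$. This is a local isometry for the inner product $Q=Q_0+\phi\otimes\phi$, where $Q_0$ makes $u_i,v_i$ orthonormal.

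In additive notation $s_i^2=2u_i-v_i$ and $y_i=v_i-u_i$. Hence
\[
Q(s_i^2,y_i)=-3+3\cdot1=0 .
\]
So $Q$ is $G$-invariant, and the torus double covers a flat Klein bottle by a local isometry. Join each of the three tori to its Klein bottle by a tube. By~(G2) the result is nonpositively curved.

Its fundamental group $\widehat\Gamma$ arises by amalgamating the $\Delta_i$ with $A\times\Z$ along the graphs of $\phi$ over $\langle u_i,v_i\rangle$. The map $a\mapsto(a,\phi(a))$ and the projection $A\times\Z\to A$ extend, by the identity on the $\Delta_i$, to homomorphisms $\Gamma\to\widehat\Gamma\to\Gamma$. Their composite is the identity.
\end{proof}


\section{Closed aspherical manifolds}\label{sec:manifolds}

Let $J\to B$ be the double cover of Subsection~\ref{subsec:Klein}, and fix $d\ge4$. Like every finite $2$-complex, $B$ is a spine of a compact PL $4$-manifold $W$. Indeed, a simplexwise linear map $B\to\R^4$ with vertices in general position is locally injective, and one takes the induced regular neighborhood.

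Let $K$ be the double of $W\times D^{d-4}$. It is a closed PL $d$-manifold which retracts to $B$. So $J\to B$ extends to a double cover $\overline K\to K$. Triangulate $K$ so that $B$ is a full subcomplex with affine simplices. Then each simplex $\sigma\not\subseteq B$ meets $B$ in a single proper face or not at all.

\subsection{Relative hyperbolization}

Following~\cite{Hu}, we define a space $h_i(P)\subseteq h_i(K)$ for each subcomplex $P\subseteq K$. Let $h_0(P)$ be the union of $P\cap B$ and the vertices of $P$. For $i\ge1$ put
\[
h_i(P)=\bigl(h_{i-1}(P)\times\{\pm1\}\bigr)\ \cup\ \coprod_\sigma h_{i-1}(\partial\sigma)\times[-1,1].
\]
Here $\sigma$ runs over the $i$-simplices of $P$ which do not lie in $B$, and the tubes are attached by the inclusions. Regard $h_{i-1}(P)=h_{i-1}(P)\times\{1\}$ as a subspace of $h_i(P)$. Forgetting the last coordinate is a retraction onto it.

The same construction for the pair $(\overline K,J)$ gives a double cover $h_i(\overline K)\to h_i(K)$. We equip $h_i(\overline K)$ with the metric obtained from Lemma~\ref{lem:J} and product metrics on the tubes.

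\begin{lemma}\label{lem:hyperbolization}
\begin{enumerate}
\item The space $h_d(K)$ is a closed PL $d$-manifold;
\item Each $h_i(\overline K)$ is nonpositively curved.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K_i$ be the union of $B$ and the $i$-skeleton of $K$. We show by induction that every point of $h_i(K)$ has a neighborhood which is PL homeomorphic to an open subset of $K_i$, in such a way that $h_i(P)$ corresponds to $P\cap K_i$ for all $P$. For $i=0$ the two spaces are equal.

Assume the claim for $i-1$. Then $h_{i-1}(\partial\sigma)$ is a closed PL $(i-1)$-manifold for each $i$-simplex $\sigma$. So the open tube of $\sigma$ is locally homeomorphic to the interior of $\sigma$. Near either copy of $h_{i-1}(K)$, the space $h_i(K)$ is obtained by attaching a collar along each $h_{i-1}(\partial\sigma)$. Near $K_{i-1}$, the space $K_i$ is obtained by attaching a collar along each $\partial\sigma$. So the given local homeomorphisms extend. The case $i=d$ is assertion~(1).
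\\[1mm]
(2) We prove at the same time that $h_i(P)$ is locally convex in $h_i(\overline K)$ whenever the subcomplex $P\subseteq\overline K$ meets $J$ in a single simplex or not at all. For $i=0$ both claims follow from Lemma~\ref{lem:J}.

Assume them for $i-1$. They apply to $P=\partial\sigma$, so $h_i(\overline K)$ is nonpositively curved by~(G2). Local convexity of $h_i(P)$ is clear at points of the open tubes. Any other point of $h_i(P)$ has a CAT(0) neighborhood of the form $U\cup\coprod_\sigma U_\sigma\times[0,1]$. Here $U$ is a small closed ball in $h_{i-1}(\overline K)$, and the sets $U_\sigma=U\cap h_{i-1}(\partial\sigma)$ and $U_P=U\cap h_{i-1}(P)$ are convex.

Collapse the collars with $\sigma\not\subseteq P$ into $U$, apply the nearest point projection $U\to U_P$, and keep the other collars fixed. This is a $1$-Lipschitz retraction of the neighborhood onto its intersection with $h_i(P)$. Since geodesics are unique, the image of such a retraction is convex.
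\end{proof}

\subsection{The manifold $N$}

\begin{proof}[Proof of Theorem~\ref{the:manifolds}]
Let $N$ be the component of $h_d(K)$ containing $B$. It retracts to $B$, so $\Gamma\subseteq\pi_1(N)$. Its preimage $\overline N\subseteq h_d(\overline K)$ is a connected double cover containing $J$. By Lemma~\ref{lem:hyperbolization}, $N$ is a closed PL manifold and $\overline N$ is nonpositively curved. In particular $N$ is aspherical.

Let $Z$ be the universal cover of $\overline N$. Let $Z_0\subseteq Z_1\subseteq\dots\subseteq Z_d=Z$ be the components of the preimages of the $h_i(\overline K)$ which contain a base point over $J$. They are convex, and $Z_0$ is the universal cover of $J$. The retraction $\overline N\to J$ lifts to a $1$-Lipschitz retraction $c\colon Z\to Z_0$. Choose a flat plane $F\subseteq Z_0$ which is invariant under $\langle v_3,u_1\rangle$. By Theorem~\ref{the:nonexistence} it suffices to show that $F$ is solitary in $Z$.

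Suppose that $F=F\times\{0\}$ bounds a slab $F\times[0,r]$ in $Z$. Let $i$ be the least index such that $Z_i$ contains the slab. Then $i\ge1$, because $Z_0$ is a $2$-complex. The function $d(-,Z_{i-1})$ is convex and bounded on each plane $F\times\{t\}$, hence constant on it. By continuity there is a $t$ for which this constant lies strictly between $0$ and $1$. The plane $F\times\{t\}$ then lies over the union of the open tubes of $h_i(\overline K)$. Being connected, it lies over the tube of a single simplex $\sigma$.

The retraction $\overline N\to J$ sends the part of this tube in $\overline N$ into the simplex $\sigma\cap J$. So $c(F\times\{t\})$ lies in one lift of that simplex and is bounded. But $c$ is $1$-Lipschitz and fixes $F$. Hence $F$ lies within distance $r$ of a bounded set, which is absurd.
\end{proof}


\section{Mapping class groups}\label{sec:mcg}

We refer to~\cite{FM} for the standard facts on Dehn twists, the lantern relation and braid groups. Write $T_c$ for the twist about a curve $c$, and $\sigma_i\in\Mod_{0,m}$ for the half twist exchanging the marked points $i$ and $i+1$.

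\subsection{The braid group on four strands}

Let $H\subseteq\Mod_{0,5}$ be the stabilizer of the marked point $5$. It has index five and is the quotient of the braid group $B_4$ by its center. T.~Brady showed that $H$ acts geometrically on a $2$-dimensional piecewise Euclidean CAT(0) complex, see~\cite{Brady} and~\cite{CP}. Every flat plane in that complex is solitary.

\begin{lemma}\label{lem:B4}
Every geometric action of $H$ on a proper CAT(0) space satisfies $\angle(\sigma_1,\sigma_3)\ge2\pi/3$.
\end{lemma}

\begin{proof}
An essential curve has exactly two marked points on one side. Call it \emph{special} if $5$ is one of them, and \emph{ordinary} otherwise. The group $H$ acts transitively on the curves of each kind, and on the pairs of disjoint curves of given kinds. Let $\ell$ and $\ell'$ be the translation lengths of ordinary and special twists. Twists about two disjoint ordinary curves have the angle $\theta=\angle(\sigma_1,\sigma_3)$. Let $\varphi$ be the angle between the twists about disjoint curves of different kinds.

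Apply the lantern relation on the side of a curve $c$ with three marked points. It gives $T_c=T_{b}T_{b'}T_{b''}$, where $b,b',b''$ enclose the three pairs of these points. Evaluate the homomorphism $(T_c\mid-)$ on this relation and use~\eqref{eq:pairing}. For special and for ordinary $c$ we get, respectively,
\[
\ell'=3\ell\cos\varphi\qquad\text{and}\qquad \ell=\ell\cos\theta+2\ell'\cos\varphi .
\]
Hence $\cos\varphi>0$ and $6\cos^2\varphi=1-\cos\theta$. This means $\sqrt3\cos\varphi=\sin(\theta/2)$.

Place the marked points cyclically on the equator. The curves around the equatorial arcs $12$, $34$, $51$, $23$, $45$ form a cycle in which consecutive curves are disjoint. A product of nonzero powers of twists about disjoint curves determines these curves. So the five twists satisfy the hypotheses of Theorem~\ref{the:angle_sum}, with Brady's complex as $Z$. We obtain $\theta+4\varphi\ge2\pi$, and therefore $\cos\varphi\le\sin(\theta/4)$. Thus
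\[
2\sin(\theta/4)\cos(\theta/4)=\sin(\theta/2)\le\sqrt3\,\sin(\theta/4).
\]
It follows that $\cos(\theta/4)\le\sqrt3/2$, that is, $\theta\ge2\pi/3$.
\end{proof}

\subsection{Spheres with marked points and genus two}

\begin{proof}[Proof of Theorem~\ref{the:mcg}]
Suppose that $\Mod_{0,m}$ acts geometrically on a proper CAT(0) space $X$, where $m\ge5$. The $\sigma_i$ are conjugate, and we rescale so that $|\sigma_i|=1$. We have $\sigma_1^2=(\sigma_3\cdots\sigma_{m-1})^{m-2}$, since both sides are the twist about the same curve. The elements $\sigma_3,\dots,\sigma_{m-1}$ are conjugate within $C(\sigma_1)$. Hence
\[
(\sigma_1\mid\sigma_j)=\kappa:=\frac{2}{(m-2)(m-3)}\qquad\text{for }j\ge3 .
\]
For $m=5$ this says $\cos\angle(\sigma_1,\sigma_3)=1/3$, which contradicts Lemma~\ref{lem:B4}.

Let $m\ge6$. Let $c_k$ be the standard curve around the first $k$ marked points, and let $E$ be the free abelian group generated by the twists about $c_4,\dots,c_{m-2}$. Put
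\[
T:=T_{c_4}=(\sigma_1\sigma_2\sigma_3)^4=(\sigma_5\cdots\sigma_{m-1})^{m-4}.
\]
The subgroup $B_4=\langle\sigma_1,\sigma_2,\sigma_3\rangle$ centralizes $E$, and $B_4\cap E=\langle T\rangle$ is the center of $B_4$. The group $C(E)$ preserves each of the curves $c_4,\dots,c_{m-2}$. Apart from the disk with four marked points, all complementary pieces of these curves are pairs of pants. So $B_4E$ has finite index in $C(E)$. By Lemma~\ref{lem:flat_tori}~(3), the group $H=B_4E/E$ acts geometrically on the factor $Y$ of $\Min(E)$.

The elements $\sigma_1,\sigma_2,\sigma_3$ are conjugate in $B_4$. The first expression for $T$ therefore gives $\tau_E(\sigma_i)=T/12$ for $i\le3$, and $(T\mid\sigma_1)=|T|^2/12$. The second gives $(\sigma_1\mid T)=(m-4)(m-5)\kappa<2$. These two pairings agree by~\eqref{eq:pairing}. Hence $\mu:=|T|^2/144$ is less than $1/6$.

By Lemma~\ref{lem:flat_tori}~(2), the angle between $\sigma_1$ and $\sigma_3$ measured in $Y$ has cosine
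\[
\frac{\kappa-\mu}{1-\mu}>-\frac{\mu}{1-\mu}>-\frac15 .
\]
This contradicts Lemma~\ref{lem:B4}.

Finally, $\Mod_{0,6}$ is the quotient of $\Mod_{2,0}$ by the central hyperelliptic involution~\cite[Section~9.4]{FM}. Suppose that $\Mod_{2,0}$ acts geometrically on a proper CAT(0) space. The fixed set of the involution is nonempty, closed, convex and invariant. So $\Mod_{0,6}$ acts geometrically on it, which we have just excluded.
\end{proof}


\section{Appendix: Open questions}\label{sec:questions}

Our arguments leave the following questions unanswered.

\begin{enumerate}
\item The metric in Theorem~\ref{the:manifolds} is singular. Is there a closed Riemannian manifold of nonpositive sectional curvature whose fundamental group has a finite extension which is not CAT(0)?

\item Suppose that a subgroup of finite index in $\Lambda$ acts geometrically on a CAT(0) cube complex. Is $\Lambda$ a CAT(0) group?

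\item Is a finite extension of a word hyperbolic CAT(0) group again CAT(0)? Theorem~\ref{the:angle_sum} says nothing in the absence of flat planes.
\end{enumerate}


\end{document}
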